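\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{tm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\RHom}{\mathrm{RHom}}\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ka}{\kappa}\newcommand{\ga}{\gamma}\newcommand{\ep}{\varepsilon}
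\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title{Stably rational cubic fourfolds of discriminant 62}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that $X\times\PP^1$ is rational for every smooth complex cubic fourfold $X$ in the Hassett divisor $\cC_{62}$. This is the first admissible discriminant after the known cases $14$, $26$, $38$ and $42$. The birational map is obtained by following a Lagrangian fivefold through three walls for Bridgeland stability. We also discuss actions of groups of odd order on these cubic fourfolds.
\end{abstract}
\maketitle

\section{Introduction}
The groups of symplectic automorphisms of smooth complex cubic fourfolds were found by Laza and Zheng \cite{LZ22}, and Koike \cite{Ko24} obtained the invariant cubics from the projective representations of these groups. One source of interest in such families is the rationality problem. A cubic fourfold with more than two symplectic automorphisms has an associated K3 surface \cite{Ou21}, and one with a symplectic automorphism of odd prime order is rational \cite{BGM25}. However, these rational families have dimension at most $8$ in a moduli space of dimension $20$.

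The very general cubic fourfold is irrational \cite{KKPY25}, and the largest candidates for rational families are Hassett's irreducible divisors $\cC_d$ \cite{Ha00}. Recall that $X\in\cC_d$ if $X$ has a \emph{labelling} of discriminant $d$, that is, a saturated lattice of rank $2$ and discriminant $d$ in $H^{2,2}(X,\ZZ)$ containing the square of the hyperplane class. There is an associated K3 surface for the admissible values
\[ d=14,\quad 26,\quad 38,\quad 42,\quad 62,\quad 74,\quad 78,\quad\dots \]
Rationality goes back to Fano for $d=14$, and it is due to Russo and Staglian\`o for $d=26,38,42$ \cite{RS19,RS23}. According to \cite{OA26}, it fails for the very general member when $d$ is sufficiently large.

Little more is known about stable rationality. If $4\nmid d$, then $X$ has a decomposition of the diagonal \cite{Vo17} and a unirational parametrization of odd degree \cite{Un26}. Tschinkel and Zhang \cite{TZ26} constructed special stably rational cubics in all dimensions $\geq3$. As far as we know, no divisor other than the four above was known to consist of stably rational cubic fourfolds. In this paper we treat the next case.

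\begin{tm}\label{T1}
If $X$ is a smooth cubic fourfold in $\cC_{62}$, then $X\times\PP^1$ is rational.
\end{tm}

We do not know whether $X$ itself is rational. Theorem \ref{T1} follows by specialization from a canonical birational map.

\begin{tm}\label{T2}
Let $X\in\cC_{62}$ be such that $H^{2,2}(X,\ZZ)$ has rank $2$. There is a spherical sheaf $E$ of rank $2$ with $c_1(E)=2h$ in the Kuznetsov component of $X$, such that the complete linear system $|5\zeta+2h|$ defines a birational map
\[ \PP(E)\dashrightarrow\PP^5 . \]
Here $h$ is the hyperplane class and $\zeta$ is the tautological class.
\end{tm}

We prove this in the following three steps.

\smallskip\noindent
(1) Regard a point of $Y=\PP(E)$ as an extension of $E$ by the object attached to a point of $X$. This maps $Y$ onto a Lagrangian subvariety of a hyperk\"ahler tenfold $M_1$, which has two successive flops $M_1\dashrightarrow M_2\dashrightarrow M_3$ (section \ref{S3}).

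\noindent
(2) Show that $Y$ meets the centre of the first flop in a family of conics, and compute two intersection numbers on the strict transform of $Y$ in $M_2$ (section \ref{S4}).

\noindent
(3) Deduce that the next contraction of $M_3$ is not generically finite on $Y$. Its exceptional locus is $\PP^5$, so $Y$ is birational to $\PP^5$ (section \ref{S5}).

\smallskip
No computer calculation is needed. In the last section we return to the projective representations considered in \cite{Ko24}.

\begin{tm}\label{T3}
Let $G\subset\mathrm{PGL}_6(\CC)$ be a group of odd order which preserves a smooth cubic fourfold $X\subset\PP^5$ and a labelling of $X$ of discriminant $62$. Then there is a linear representation $T$ of $G$ such that $X\times\PP^1\times T$ is $G$-birational to $\PP^5\times T$, where $G$ acts trivially on $\PP^1$.
\end{tm}

The shape of our map, a flop followed by a contraction, is that of the trisecant flops of \cite{RS23}. The description of $X$ as a Lagrangian family of stable objects is due to \cite{LLSvS17,AL17,LPZ23}. The wall-crossing methods are those of Markman \cite{Ma01} and Bayer--Macr\`i \cite{BM14a,BM14b}. Lagrangian subvarieties were followed through walls, for another purpose, in \cite{FMOS22}.

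\medskip\noindent
{\bf Notations.} Until the end of section \ref{SS-T2}, $X$ is as in Theorem \ref{T2}. Thus
\[ H^{2,2}(X,\ZZ)=\ZZ h^2\oplus\ZZ(\tfrac13h^2+\ga),\qquad h\ga=0,\qquad \ga^2=\tfrac{62}{3}, \]
and $X$ contains no plane. We also use the following conventions.
\begin{itemize}
\item $F$ is the variety of lines on $X$.
\item $\PP(E)$ parametrizes quotients of the sheaf $E$. Other projectivizations parametrize lines.
\item Functors are derived, and the \emph{fibre} of a morphism is its cone shifted by $-1$.
\item $\phi(J)$ is the phase of a semistable object $J$.
\end{itemize}

\section{Kuznetsov components and stability conditions}
\subsection{The Mukai lattice}
The Kuznetsov component $\cA=\la\cO,\cO(1),\cO(2)\ra^\perp\subset D^b(X)$ has Serre functor $[2]$. Let $\pr:D^b(X)\to\cA$ be the left adjoint of the inclusion. Then $\Phi=\pr(-\otimes\cO(1))$ is an autoequivalence of $\cA$ with $\Phi^3=[2]$ (see \cite{Ku04}). Let $\Lambda$ be the numerical Grothendieck group of $\cA$, with the even pairing $(u,u')=-\chi(u,u')$.

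\begin{lem}\label{L-lattice}
For $u\in\Lambda$ we have
\begin{equation}\label{E-ch}
\ch(u)e^{h/2}=p+\frac q2h+\Big(m\ga-\frac{5p}{24}h^2\Big)-\frac{7q}{48}h^3+\frac{17p}{384}h^4 .
\end{equation}
This identifies $\Lambda$ with the lattice of $(p,q,m)\in\ZZ^3$ such that $p\equiv q \pmod 2$ and $p+m\equiv0\pmod 3$, with
\[ u^2=\tfrac16(p^2+3q^2-124m^2). \]
\end{lem}
\begin{proof}
Define $p,q,m$ by the rank, by $c_1$, and by the $\ga$-component of $\ch_2$. We have $\mathrm{td}(X)=e^{3h/2}(1+\frac18h^2-\frac7{384}h^4)$. The equations $\chi(\cO(i),u)=0$ for $i=0,1,2$ give the other coefficients, and Riemann--Roch gives $u^2$. Integrality and the congruences follow from $c_1(u)=\frac{q-p}2h$ and $c_2(u)\equiv\frac p3h^2-m\ga \pmod{\ZZ h^2}$. The lattice so defined has discriminant $62$. So has $\Lambda$, being the orthogonal complement of the transcendental lattice in the unimodular Mukai lattice \cite[Theorem 29.2]{BLMNPS21}.
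\end{proof}

The sublattice $m=0$ is of type $A_2$. We shall often use that
\begin{equation}\label{E-112}
u^2\geq-2,\ \ m\neq0\quad\Longrightarrow\quad p^2+3q^2\geq124m^2-12\geq112m^2 .
\end{equation}

\subsection{Moduli spaces}
For a family $\cF$ of objects of class $u$ over a projective variety $T$, define $R(\cF)\in\Lambda\otimes N^1(T)_\QQ$ by
\[ ([J],R(\cF))=-c_1(\RHom(J,\cF))\qquad(J\in\cA). \]
It is additive in exact triangles, and $R(\cF\otimes L)=R(\cF)+u\,c_1(L)$ for a line bundle $L$ on $T$.

Let $\sigma_*$ be the stability condition on $\cA$ constructed in \cite{BLMS23}. The kernel of its central charge is spanned by $(0,0,1)$. The following facts hold on the connected component of $\sigma_*$, and hence on its image under $\Phi$. For (S1)--(S3), see \cite[Theorem 21.25 and \S29]{BLMNPS21} and \cite{BM14a}.

\smallskip\noindent
(S1) Sending a stability condition to its central charge gives a covering of a connected component of the set of $Z:\Lambda_\RR\to\CC$ whose kernel is a negative line containing no class of square $-2$.

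\noindent
(S2) The class $u$ of a stable object satisfies $u^2\geq-2$, and the moduli space of stable objects of class $u$ is smooth and symplectic of dimension $u^2+2$. If $u$ is primitive, $u^2\geq-2$, and there is no strictly semistable object of class $u$, then this space is non-empty, irreducible and projective.

\noindent
(S3) For a family $\cF$ of semistable objects of class $u$, the divisor class
\[ \lambda=\mathrm{Im}\big(-Z(R(\cF))/Z(u)\big) \]
is nef. It has degree $0$ on a curve if and only if two general points of the curve are S-equivalent. Suppose that $u$ is primitive, $u^2>0$, and the stability condition lies in the closure of a chamber. Then $\lambda$ is big on the moduli space of that chamber. It is therefore semiample if it is rational.

\noindent
(S4) Along a path on which the real span of $u$ and $\ker Z$ is constant, the stable and the semistable objects of class $u$ do not change. Indeed, semistability is a closed condition, while the stable factors of a semistable object remain stable nearby and keep equal phases.

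\noindent
(S5) A family over a smooth base defines a $2$-form on the base, which for a family of stable objects is the pull-back of the symplectic form (see \cite{KM09}). It is a component of the Chern character. Hence it is additive in exact triangles, unchanged by twisting with line bundles on the base, and zero for constant families.

\subsection{Points, lines and conics}
For a point $x\in X$ and a line $\ell\subset X$, put
\[ P_x=\pr(\cO_x)[-3],\qquad A_\ell=\pr(\cO_\ell(2))[-3],\qquad B_\ell=\pr(\cO_\ell(1))[-2]. \]
Let $Q_\ell\in\cA$ be the fibre of the non-zero morphism $I_\ell\to\cO(-1)[2]$. The classes of these objects are
\[ [P_x]=(6,0,0),\quad [A_\ell]=(3,-1,0),\quad [B_\ell]=(3,1,0),\quad [Q_\ell]=(0,2,0). \]
By adjunction, the family $\cP$ of the objects $P_x$ over $X$ can be normalized so that
\begin{equation}\label{E-P}
\RHom(\cP,J)=J[-1],\qquad \RHom(J,\cP)=J^\vee[-1]\qquad(J\in\cA).
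\end{equation}
Hence $R(\cP)=(3h,-h,0)$. The $2$-form of $\cP$ is zero because $H^0(\Omega_X^2)=0$.

If $z=(z_1,z_2,z_3)$ are local equations of $\ell$, the Koszul resolution shows that locally
\begin{equation}\label{E-Q}
Q_\ell\cong\big[\,\cO^3\xrightarrow{\ z\wedge\ }\textstyle\bigwedge^2\cO^3\,\big]\qquad\text{in degrees }-1,0 .
\end{equation}
So $\Hom(P_x,Q_\ell)$ and $\Ext^1(P_x,Q_\ell)$ have dimension $1$ if $x\notin\ell$, and dimension $3$ if $x\in\ell$. In particular, $P_x$ determines $x$.

\begin{lem}\label{L-conic}
Let $\Pi$ be a plane with $X\cap\Pi=\ell+C$. Then $\pr(\cO_C(2))\cong Q_\ell[2]$, and the fibre of $\cO_C(2)\to\pr(\cO_C(2))$ is a complex of vector bundles in degrees $-2,-1,0$.
\end{lem}
\begin{proof}
Put $\Gamma=X\cap\Pi$, so that $0\to\cO_\ell\to\cO_\Gamma(2)\to\cO_C(2)\to0$ is exact. The Koszul resolution gives a morphism $\cO_\Gamma(2)\to\cO(-1)[3]$ with fibre $[\cO^3\to\cO(1)^3\to\cO(2)]$. Its restriction to $\cO_\ell$ is non-zero by Serre duality, since $H^1(\cO_\ell(-2))\to H^1(\cO_\Gamma)$ is surjective. This restriction factors through $\cO_\ell\to I_\ell[1]$, whose fibre is $\cO$. Taking cones, we obtain a morphism $\cO_C(2)\to Q_\ell[2]$ whose fibre is of the stated form and lies in $\la\cO,\cO(1),\cO(2)\ra$.
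\end{proof}

\begin{prop}\label{P-sigma}
There is a stability condition $\sigma$ with central charge $p+iq$ for which all $P_x$, $Q_\ell$ and $A_\ell$ are stable, with
\[ \phi(P_x)=0,\qquad\phi(Q_\ell)=\tfrac12,\qquad-\tfrac12<\phi(A_\ell)<0 . \]
\end{prop}
\begin{proof}
Let $\pr'=\Phi^{-1}\circ\pr(-\otimes\cO(1))$ be the projection to $\cA$ which kills $\cO(-1),\cO,\cO(1)$. Then $Q_\ell=\pr'(\cO_\ell)[-1]$. Also $B_\ell=\pr'(\cO_\ell(1))[-2]$, because $\RHom(\cO(2),\cO_\ell(1))=0$. Hence
\[ \Phi Q_\ell=B_\ell[1],\qquad\Phi B_\ell=A_\ell[1],\qquad\Phi A_\ell=Q_\ell . \]

By \cite[Theorem 1.1]{LPZ23}, the objects $Q_\ell$ are $\sigma_*$-stable and their moduli space is $F$. By \cite[Theorem 1.2]{LPZ23}, the object $\pr'(I_{\Gamma/S}(2))$ is $\sigma_*$-stable for every generalized twisted cubic $\Gamma$ in a cubic surface $S\subset X$. Take for $\Gamma$ a plane cubic with an embedded point at $x$. Then $I_{\Gamma/S}(2)=I_{x/S}(1)$, so $\pr'(\cO_x)$ is $\sigma_*$-stable (cf.\ \cite{AL17}).

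Given $\ell$, choose a point $x\in\ell$ and a second line $\ell'$ meeting $\ell$, and let $\ell''$ be the residual line. The sequence $\cO_\ell\to\cO_\ell(1)\to\cO_x$, and Lemma \ref{L-conic} for $C=\ell+\ell'$, give triangles
\[ Q_\ell[1]\to B_\ell[2]\to\pr'(\cO_x),\qquad Q_{\ell''}[2]\to A_\ell[3]\to B_{\ell'}[3]. \]
We show that the middle terms are $\sigma_*$-stable, first for the left triangle and then for the right one. Write either triangle as $J_1\to J\to J_2$. The objects $J_i$ are stable, their classes form a basis of $A_2$, and $J$ is simple with $\dim\Ext^1(J,J)=4$.

The triangle does not split, so $|\phi(J_1)-\phi(J_2)|<1$ by Serre duality. If $\phi(J_1)>\phi(J_2)$, then $\Hom(J_1,J_2)=0$, and Mukai's lemma \cite[\S2]{BB17} gives $4\geq\sum\dim\Ext^1(J_i,J_i)\geq8$. Thus $\phi(J_1)<\phi(J_2)$. The central charges of the stable factors of $J$ then lie in the parallelogram spanned by those of $J_1$ and $J_2$. On this parallelogram $p^2+3q^2\leq36$, so by \eqref{E-112} the factors have classes in $A_2$. If $J$ were not stable, it would have a stable subobject of the same class and phase as $J_2$, and this would split the triangle.

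Therefore $P_x,Q_\ell,A_\ell$ are stable for $\Phi\sigma_*$. Since $\Hom(P_x,Q_\ell)$ and $\Ext^1(P_x,Q_\ell)$ are non-zero, we have $0<\phi(Q_\ell)-\phi(P_x)<1$. We obtain $\sigma$ from $\Phi\sigma_*$ by the action of $\widetilde{\mathrm{GL}}{}_2^+(\RR)$. The phase of $A_\ell$ is determined by the triangle $A_\ell\to P_x\to B_\ell$ for $x\in\ell$, whose first map is non-zero because $B_\ell$ is simple.
\end{proof}

\section{A spherical sheaf of rank two}\label{S3}
\subsection{A disc of stability conditions}
Let $\Delta$ be the set of $n=(a,b,1)\in\Lambda_\RR$ with $a^2+3b^2<112$. We have $n^2<-2$ on $\Delta$. By \eqref{E-112} and (S1), $\sigma$ extends to a continuous family $\sigma_n$ ($n\in\Delta$) with central charges
\begin{equation}\label{E-Z}
Z_n(p,q,m)=(p-am)+i(q-bm).
\end{equation}
We often write $n=(a,b)$. Consider the two classes of square $-2$
\[ e=(2,6,1),\qquad e'=(8,4,1). \]

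\begin{lem}\label{L-disc}
{\rm(1)} The objects $A_\ell$ and $Q_\ell$ are stable on all of $\Delta$, and the moduli space for the class $(0,2,0)$ is $F$.

\noindent{\rm(2)} There are objects $E,E'$ of classes $e,e'$ which are stable on all of $\Delta$. We normalize them so that their $\sigma$-phases lie in $(0,\frac12)$.

\noindent{\rm(3)} The object $P_x$ is stable at $(0,b)$ for $0\leq b<6$. At $(0,6)$ it is stable, or it has exactly two stable factors, $E$ and an object $K_x$ of class $(4,-6,-1)$.
\end{lem}
\begin{proof}
If an object of class $u$ is strictly semistable at $n$, its stable factors have classes $u_i=t_iu+s_in$ with $0<t_i<1$.

(1) By (S4) we may move $n$ inside $\Delta$, parallel to $u$, until $(n,u)=0$. Since $u^2=2$, we then have $(u_i,u)=1$. Some factor has $m>0$, and it satisfies $-2\leq u_i^2<\frac12-2m^2$. So $m=1$ and $p^2+3q^2=112$. The solutions are $(\pm2,\pm6)$, $(\pm8,\pm4)$ and $(\pm10,\pm2)$. For each of them both $(u_i,[Q_\ell])=q$ and $(u_i,[A_\ell])=\frac{p-q}2$ are even, a contradiction. Finally, $F$ is open and closed in the irreducible moduli space.

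(2) Some factor has $m>0$. Then $u_i/m$ lies on the open segment between $n$ and $u\in\partial\Delta$, hence in $\Delta$. This contradicts \eqref{E-112}. So there is no strictly semistable object, and we apply (S2).

(3) A factor has class $(p,bm,m)$ with $0<p<6$, and $m\neq0$ by the congruences. By \eqref{E-112} we have $25+108m^2\geq124m^2-12$, so $m=\pm1$ and $p^2+3b^2\geq112$. Thus $b=6$, and the congruences leave only $(2,6,1)$ and $(4,-6,-1)$.
\end{proof}

The objects $P_x$ and $E'$ are stable of the same phase at $(0,4)$, and so are $A_\ell$ and $E'$ at $(5,5)$. Therefore
\begin{equation}\label{E-van}
\Hom(P_x,E')=0,\qquad\Hom(A_\ell,E')=0 .
\end{equation}

\subsection{The fivefold $Y$}
\begin{lem}\label{L-E}
The object $E$ is a sheaf of rank $2$ with $c_1(E)=2h$, locally free outside a closed set $X_1$ of dimension at most $1$. The scheme $\pi:Y=\PP(E)\to X$ is integral and normal of dimension $5$, with $\dim\pi^{-1}(X_1)\leq3$ and $\mathrm{Cl}(Y)=\ZZ\zeta\oplus\ZZ h$.
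\end{lem}
\begin{proof}
By comparing phases, $\RHom(P_x,E)$ is concentrated in degrees $0$ and $1$. By Lemma \ref{L-disc} (3), $\Hom(P_x,E)$ has dimension at most $1$. Let $X_1$ be the locus where it is non-zero.

The map $x\mapsto K_x$ sends $X_1$ to a symplectic surface. By (S5) its image is isotropic, so it has dimension at most $1$. The map contracts no curve by (S3), because the class $\lambda$ of $\cP$ at $(0,6)$ is $h/6$. Hence $\dim X_1\leq1$.

By \eqref{E-P}, $E$ is locally the cokernel of an injective map $\cO\to\cO^3$ vanishing on $X_1$. So $Y$ is locally a hypersurface in $X\times\PP^2$, and it is a $\PP^1$-bundle outside a closed set of dimension at most $3$. The assertions follow.
\end{proof}

Put $\ka=2\zeta+h=-K_Y$. By \eqref{E-P}, the quotient $\pi^*E\to\cO(\zeta)$ defines a family of non-split extensions $\cP\otimes\cO(\zeta)\to\cV\to E$ over $Y$. Its members $V_y$ have class $v$, where
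\[ v=(8,6,1),\qquad v^2=8,\qquad R(\cV)=(3\ka,-h,0). \]
There is no strictly $\sigma$-semistable object of class $v$, as $(p,q)=(4,3)$ does not occur in $\Lambda$. Let $M_1$ be the moduli space of $\sigma$-stable objects of class $v$. It has dimension $10$.

\begin{lem}\label{L-f}
Each $V_y$ is $\sigma$-stable. The resulting morphism $f:Y\to M_1$ is injective outside $\pi^{-1}(X_1)$.
\end{lem}
\begin{proof}
The pairs $(p,q)$ of the stable factors of $V_y$ lie in the parallelogram spanned by $(6,0)$ and $(2,6)$. Some factor has $3\nmid p$, hence $m\neq0$. By \eqref{E-112}, the pair of any such factor is one of
\[ (8,6),\quad(2,6),\quad(4,6),\quad(7,5). \]
In the last two cases the other factors add up to $(4,0)$ or $(1,1)$. One of them must again be in this list, which is impossible. In the second case $V_y$ has a stable subobject of phase $\phi(E)$, and this splits the extension. So $V_y$ is stable.

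If $x=\pi(y)\notin X_1$, then $\Hom(V_y,E)=\CC$. Hence $V_y$ determines $P_x$ and the extension.
\end{proof}

\subsection{Walls}
The linear forms
\[ \ka=\tfrac13(p-8m),\qquad h=6m-q \]
vanish on $v$, and identify $\Lambda/\ZZ v$ with the set of pairs of integers of equal parity. Applied to $R$ of a universal family, they define rational divisor classes on every moduli space for $v$. Their pull-backs by $f$ are the classes $\ka$ and $h$ on $Y$. We put
\[ H=\tfrac12(5\ka-h),\qquad D=6H-\ka=14\ka-3h . \]
On $Y$ we have $H=5\zeta+2h$.

We move $n$ from the origin straight to $\frac{31}{43}(8,6)\in\Delta$. By (S4) this does not change $M_1$. The end point lies on the line $(n,v)=0$, that is, $4a+9b=62$. We continue along this line for $\frac{248}{43}\leq a\leq\frac{52}5$, with the central charges \eqref{E-Z}. On this segment $n^2<0$, and the class $\lambda$ is a positive multiple of $4(a-2)\ka-3(a-8)h$.

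\begin{lem}\label{L-walls}
The family $\sigma_n$ extends along this segment. Strictly semistable objects of class $v$ occur only for the three values of $a$ in Table \ref{TB}. They have exactly two stable factors, of classes $u$ and $v-u$.
\end{lem}

\begin{table}[ht]
\caption{Walls for $v$}\label{TB}
\begin{tabular}{c|c|c|c|c|c}
$a$ & $\lambda$ & $u$ & $u^2$ & $(v-u)^2$ & $(u,v-u)$\\ \hline
$8$ & $\ka$ & $e'=(8,4,1)$ & $-2$ & $2$ & $4$\\
$112/11$ & $H$ & $(-11,-1,-1)$ & $0$ & $2$ & $3$\\
$52/5$ & $D$ & $(82,20,8)$ & $-2$ & $-2$ & $6$
\end{tabular}
\end{table}

\begin{proof}
Let $w\in\Lambda\setminus\ZZ v$ lie in the span of $v$ and $n$. Put $(t,s)=\pm(\ka(w),h(w))$ with $s>0$. Then $t\equiv s\pmod2$ and $3s\geq14t$, and
\[ \delta(w):=(w,v)^2-8w^2=4t^2-24ts+5s^2 . \]
Suppose that $w^2\geq-2$ and $0\leq(w,v)\leq4$, so that $\delta\leq32$. If $t<0$, then $\delta\geq33$. If $t>0$, then $\delta\geq\frac89t^2$ and hence $t\leq6$. We are left with
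\[ (t,s)=(0,2),\ (1,5),\ (6,28),\qquad\delta=20,\ 9,\ 32 . \]
In particular $\delta\neq16$. So no class of square $-2$ lies in $\ker Z_n$, and the family extends by (S1).

Since $(n,v)=0$, the factors of a strictly semistable object have positive pairing with $v$, and one of them has pairing at most $4$. This gives the three values of $a$. For such a value, a factor $w$ satisfies $w\equiv ku\pmod{\ZZ v}$ for some integer $k$. Putting $j=(w,v)$, we have
\[ 1\leq j\leq7,\qquad j\equiv k(u,v)\pmod 8,\qquad k^2\delta(u)\leq j^2+16 . \]
Hence $j$ lies in $\{2,6\}$, $\{3,5,6\}$ and $\{4\}$ respectively. The numbers $j$ of the factors add up to $8$, and the lemma follows.
\end{proof}

Let $M_2$ and $M_3$ be the moduli spaces for $8<a<\frac{112}{11}$ and $\frac{112}{11}<a<\frac{52}5$. On either side of a wall, the objects which become strictly semistable are the non-split extensions of the two factors, in the appropriate order. For the three walls these loci have dimension $7$, $8$ and $5$. So $M_1,M_2,M_3$ are isomorphic in codimension one, compatibly with $\ka$ and $h$. They carry universal families, because $(u,v)$ takes the values $2$ and $3$.

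\section{The wall $a=8$}\label{S4}
\subsection{The Mukai flop}
The point $(8,\frac{10}3)$ lies in $\Delta$. By Lemma \ref{L-disc}, the locus $\BB\subset M_1$ destabilized at this wall consists of the non-split extensions
\begin{equation}\label{E-B}
E'\xrightarrow{\ \iota\ }V\xrightarrow{\ \rho\ }Q_\ell\xrightarrow{\ \ep\ }E'[1].
\end{equation}
As $V$ varies in $M_1$, the complexes $\RHom(E',V)$ are given by a map of vector bundles $U_0\to U_1$, where $U=U_1-U_0$ has rank $(e',v)=2$. This map degenerates exactly on $\BB$. There its kernel is a line bundle, which we denote by $\cO(-\eta)$.

For $V\in\BB$, the map $\Ext^1(V,V)\to\Ext^1(E',V)$ is surjective. Indeed, its cokernel is the kernel of $\Ext^2(Q_\ell,V)\to\Ext^2(V,V)$, and this map is dual to the isomorphism $\Hom(V,V)\to\Hom(V,Q_\ell)$. So the degeneracy scheme $\BB$ is smooth of codimension $3$. It is the bundle over $F$ with fibres $\PP\Ext^1(Q_\ell,E')=\PP^3$. The fibre of its normal bundle $N$ at $V$ is
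\[ \Ext^1(E',V)=\ep^\perp\subset\Ext^1(E',Q_\ell)=\Ext^1(Q_\ell,E')^\vee , \]
and $N=\Omega_{\BB/F}$. For the inclusion $i:\BB\to M_1$, the standard formulas for degeneracy loci give
\begin{equation}\label{E-Port}
c(N)=c(U\otimes\cO(\eta)),\qquad i_*(\eta^k)=c_{3+k}(U).
\end{equation}

The family over a line in a fibre $\PP^3$ has $R\equiv e'$ modulo $v$. So $\ka$ has degree $0$ and $H$ has degree $-1$ on such a line. The class $H$ is ample relative to the contraction defined by $\ka$, both on $M_2$ and on the Mukai flop of $M_1$ along $\BB$. Hence these two varieties coincide. Thus the blow-up $\widetilde M$ of $M_1$ along $\BB$ maps to $M_2$, and the pull-back of $H$ from $M_2$ is
\[ H'=H-\EE . \]
Here the exceptional divisor $\EE=\PP(N)$ is the variety of triples $(\ell,[\ep],[\ep'])$ with $\ep\in\Ext^1(Q_\ell,E')$ and $\ep'\in\ep^\perp$.

\subsection{Conics}
Let $W=f^{-1}(\BB)$, as a scheme. We do not prove that $Y$ is smooth or that $W$ is reduced, and the following arguments need neither.

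\begin{lem}\label{L-W}
We have $\dim W\leq3$.
\end{lem}
\begin{proof}
Over $W$, the family $\cV$ is an extension in two ways. By (S5) the image of $W$ in $F$ is isotropic, so it has dimension at most $2$. The class $\ka|_\BB$ comes from $F$, hence $\ka^3\cdot W_1\equiv0$ for every component $W_1$ of $W$. By \eqref{E-Y} in the appendix, $\ka^5=30$, $\ka^4h=72$ and $\ka^3h^2=98$. Thus $W\neq Y$. If $W_1\equiv c\ka+c'h$ were a divisor, we would have $30c+72c'=72c+98c'=0$. This gives $W_1\equiv0$, which is absurd.
\end{proof}

Let $\cU$ be the scheme of triples $(x,\ell,[\psi])$ with $0\neq\psi\in\Hom(P_x,Q_\ell)$. The local form \eqref{E-Q} holds on $X\times F$, so $\cU$ is locally given by $z\wedge\psi=0$. Therefore $\cU$ is the blow-up of $X\times F$ along the universal line. In other words, it is the universal residual conic:
\[ \cU=\{(x,\ell,\Pi)\ |\ X\cap\Pi=\ell+C,\ \ x\in C\}. \]

\begin{lem}\label{L-U}
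Let $(x,\ell,[\psi])\in\cU$, and let $C$ be the corresponding conic.

\noindent{\rm(1)} Put $\cF=\mathcal Hom_C(I_{x/C},\cO_C(2))$ and $J=\pr(\cF)[-3]$. The sequence $0\to\cO_C(2)\to\cF\to\cO_x\to0$ induces a triangle
\[ J\longrightarrow P_x\xrightarrow{\ \psi\ }Q_\ell\xrightarrow{\ s\ }J[1]. \]

\noindent{\rm(2)} If $C$ is singular, then $\Hom(J,E')=0$.

\noindent{\rm(3)} If $C$ is smooth, then $\cU\to X$ is smooth at $(x,\ell,[\psi])$.
\end{lem}
\begin{proof}
(1) Lemma \ref{L-conic} gives such a triangle with some morphism $P_x\to Q_\ell$. This morphism is adjoint to the composite $\cO_x\to\cO_C(2)[1]\to Q_\ell[3]$. The composite is non-zero, because $\cO_x$ has no non-zero morphism to a complex of vector bundles in degrees $\geq-3$. So the morphism is a multiple of $\psi$ when $x\notin\ell$. It varies algebraically over the blow-up of $X$ along $\ell$, so the same holds when $x\in\ell$.

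(2) Write $C=\ell'+\ell''$ with $x\in\ell'$, where possibly $\ell'=\ell''$. Then $I_{x/C}$ is an extension of $\cO_{\ell'}(-1)$ by $\cO_{\ell''}(-1)$. Hence $\cF$ is an extension of $\cO_{\ell''}(2)$ by $\cO_{\ell'}(2)$, and $J$ is an extension of $A_{\ell''}$ by $A_{\ell'}$. Now apply \eqref{E-van}.

(3) The space of pairs $(\ell,\Pi)$ is smooth of dimension $7$. Its tangent space injects into $H^0(N_{C/X})$, since a family of conics determines its planes and residual lines. The image generates $N_{C/X}$ outside $\ell$, where $\cU$ coincides with $X\times F$. So $N_{C/X}$ is a globally generated bundle of rank $3$ and degree $4$ on $\PP^1$, and $h^0(N_{C/X})=7$. The image is therefore all of $H^0(N_{C/X})$, and it generates $N_{C/X}$ at every point.
\end{proof}

Let $\widetilde Y$ be the blow-up of $Y$ along $W$, and let $\widetilde W$ be its exceptional divisor. We have morphisms $\widetilde Y\to\widetilde M$ and $\widetilde W\to\EE$. For a line $L\subset\PP\Ext^1(Q_\ell,E')$, let $L^\perp\subset\PP\Ext^1(E',Q_\ell)$ be the dual line, so that $L\times L^\perp\subset\EE$.

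\begin{prop}\label{P-lines}
There is a family of such lines $L$, of dimension at most $2$, such that the image of $\widetilde W$ is contained in the union of the surfaces $L\times L^\perp$.
\end{prop}
\begin{proof}
\emph{Step 1: a line $L_y$ through $f(y)$.} Let $y\in W$, $x=\pi(y)$ and $V=V_y$. Besides \eqref{E-B} we have the triangle
\[ P_x\xrightarrow{\ j\ }V\xrightarrow{\ r\ }E . \]
By \eqref{E-van}, $\psi=\rho j$ is non-zero. Let $C,\cF,J,s$ be as in Lemma \ref{L-U}. Since $\ep\psi=0$, we have $\ep=g[1]\circ s$ for some $g:J\to E'$. This $g$ is unique by \eqref{E-van}. The octahedral axiom for $\rho j$ gives a triangle
\begin{equation}\label{E-oct}
J\xrightarrow{\ g\ }E'\xrightarrow{\ r\iota\ }E .
\end{equation}
As $g\neq0$, the conic $C$ is smooth by Lemma \ref{L-U} (2), and $\cF=\cO_{\PP^1}(5)$.

Each non-zero element of $\Hom(\cO_C(2),\cF)=\CC^2$ vanishes at a point $x_1\in C$, and induces a morphism $s_1:Q_\ell\to J[1]$ with fibre $P_{x_1}$. Let $V_1$ be the fibre of $\ep_1=g[1]\circ s_1$. The octahedral axiom and \eqref{E-oct} give a triangle $P_{x_1}\to V_1\to E$. If it were split, then $P_{x_1}$ would be a direct summand of $Q_\ell$, because $\Hom(E',P_{x_1})=0$. So $V_1=V_{y_1}$ for a point $y_1$ over $x_1$. In particular $V_1$ is stable, and $\ep_1\neq0$.

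The classes $[\ep_1]$ therefore form a line $L_y$ through $[\ep]$. The points $y_1$ lie in $W$ and give the same conic and the same $g$, so $L_{y_1}=L_y$. Thus the constructible map $y\mapsto L_y$ has fibres of positive dimension. By Lemma \ref{L-W}, its image has dimension at most $2$.

\emph{Step 2: normal directions at $y$ lie in $L_y^\perp$.} A point of $\widetilde W$ over $y$ is the limit of an arc $\mathrm{Spec}\,\CC[[t]]\to Y$ which has finite order of contact $k\geq1$ with $W$. Modulo $t^k$, the arc maps to $\BB$. Hence \eqref{E-B} extends to a triangle $E'\to\cV\to\cQ$ over $\CC[t]/t^k$, where $\cQ$ is pulled back from $F$. We still write $\iota$ and $\rho$ for its morphisms. The composite $\psi=\rho j$ gives a $\CC[t]/t^k$-point of $\cU$. By Lemma \ref{L-U} (3), the pair $(\cQ,\psi)$ extends modulo $t^{k+1}$ over the given arc in $X$. Fix such an extension.

Let $o(\iota)\in\Ext^1(E',V)$ and $o(\rho)\in\Ext^1(V,Q_\ell)$ be the obstructions to extending $\iota$ and $\rho$ modulo $t^{k+1}$. Since $\BB$ is the degeneracy scheme of $U_0\to U_1$, the class $o(\iota)$ is the normal direction of the arc. So our point of $\widetilde W$ maps to $(\ell,[\ep],[\ep'])$ with $\ep'=\rho\,o(\iota)$. The morphisms $j$, $\rho j$ and $\rho\iota=0$ all extend, and the Leibniz rule gives
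\[ o(\rho)\,j=0,\qquad\ep'=-o(\rho)\,\iota . \]
By the first equation, $o(\rho)$ factors through $r$. Hence $\ep'$ factors through $r\iota$, and $\ep'g=0$ by \eqref{E-oct}. So $\ep'$ annihilates every $\ep_1=g[1]\circ s_1$, that is, $[\ep']\in L_y^\perp$.
\end{proof}

\subsection{Intersection numbers}
For a class $\beta$ of codimension $2$ on $\BB$, put
\[ \la\beta\ra=-\frac12\int_Yf^*i_*\beta . \]

\begin{lem}\label{L-flop}
We have
\begin{align*}
\int_{\widetilde Y}H'^5&=\int_YH^5+\big\la10H^2-5Hc_1(N)+c_1(N)^2-c_2(N)\big\ra,\\
\int_{\widetilde Y}\ka H'^4&=\int_Y\ka H^4+\big\la\ka(4H-c_1(N))\big\ra .
\end{align*}
\end{lem}
\begin{proof}
Since $H'=H-\EE$, we have
\[ \int_{\widetilde Y}(H'^5-H^5)=-\int_{\widetilde W}\sum_{k=0}^4H^kH'^{4-k},\qquad
\int_{\widetilde Y}\ka(H'^4-H^4)=-\int_{\widetilde W}\ka\sum_{k=0}^3H^kH'^{3-k}. \]
The formula for an intersection product in terms of the normal cone \cite[Proposition 6.1]{Fu98} gives
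\[ -2\la\beta\ra=\int_{\widetilde W}\beta\,c_2(N/\cO(-1)). \]
All these integrands come from $\EE$. By Proposition \ref{P-lines}, the push-forward to $\EE$ of the $4$-cycle $[\widetilde W]$ is a rational linear combination of the cycles swept out by $L\times L^\perp$, where $L$ varies over a smooth projective surface $S$. So it suffices to compare the integrals on one such $(\PP^1\times\PP^1)$-bundle.

Let $\xi$ and $\xi'$ be half of the relative anticanonical classes of the bundles of lines $L$ and $L^\perp$. Then $\xi^2$ and $\xi'^2$ come from $S$. The class $\ka$ comes from $S$ as well, and $H=\alpha-\xi$ with $\alpha$ from $S$. The bundle $N=\Omega_{\BB/F}$ has the quotient $\Omega_L$, of class $-2\xi$. Its kernel $N'$ has $\PP(N')=L\times L^\perp$ and $c_1(N')=2(\nu-\xi)$, with $\nu$ from $S$. It follows that $c_2(N')=(\nu-\xi)^2-\xi'^2$ and $-\EE=\xi+\xi'-\nu$. Hence
\[ H'=\alpha-\nu+\xi',\qquad c_1(N)=2\nu-4\xi,\qquad c_2(N)=\nu^2-\xi'^2+5\xi^2-6\nu\xi . \]
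Only the terms which are odd in both $\xi$ and $\xi'$ contribute to the integrals. The two differences above become
\[ \int_S(10\alpha^2-10\alpha\nu+3\nu^2+\xi^2+\xi'^2),\qquad\int_S\ka(4\alpha-2\nu). \]

On the other hand, integrating $c_2(N/\cO(-1))$ along $L^\perp$ gives $-2\xi$. So $\la\beta\ra$ becomes the integral of $\xi\beta$ over the bundle of lines $L$. For $\beta=H^2$, $Hc_1(N)$, $c_1(N)^2$, $c_2(N)$, $\ka H$ and $\ka c_1(N)$, this is the integral over $S$ of
\[ \alpha^2+\xi^2,\quad2\alpha\nu+4\xi^2,\quad4\nu^2+16\xi^2,\quad\nu^2-\xi'^2+5\xi^2,\quad\ka\alpha,\quad2\ka\nu \]
respectively. Both identities follow.
\end{proof}

By \eqref{E-Port}, the right hand sides in Lemma \ref{L-flop} depend only on the Chern characters of $E$ and $E'$. We evaluate them in the appendix and obtain the following.

\begin{prop}\label{P-num}
Let $Y_2\subset M_2$ be the image of $\widetilde Y$. Then
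\[ H^5\cdot Y_2=1,\qquad\ka H^4\cdot Y_2=6,\qquad DH^4\cdot Y_2=0 . \]
\end{prop}

\section{The walls $a=112/11$ and $a=52/5$}\label{S5}
\subsection{Proof of Theorem \ref{T2}}\label{SS-T2}
By Lemmas \ref{L-f} and \ref{L-W}, $Y_2$ is birational to $Y$. The class $H$ is nef on $Y_2$ by (S3), and it is big by Proposition \ref{P-num}.

Suppose that $Y_2$ lies in the locus destabilized at $a=112/11$. Taking the two stable factors maps $Y_2$ to a symplectic variety of dimension $2+4$. Since $Y_2$ is unirational, the image is isotropic and has dimension at most $3$. So $Y_2$ is covered by curves of S-equivalent objects. These have $H$-degree $0$, contrary to the bigness of $H$. Hence $Y_2$ has a strict transform $Y_3\subset M_3$.

At $a=52/5$, the two factors $S_1,S_2$ have square $-2$, so each is the unique stable object of its class and phase. By Table \ref{TB}, $\dim\Ext^1(S_2,S_1)=6$. The destabilized locus in $M_3$ is therefore the image of an injective morphism
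\[ \PP^5\longrightarrow M_3 . \]
By (S3), a multiple of $D$ defines a morphism on $M_3$ which contracts only curves in this $\PP^5$.

Suppose that $Y_3\neq\PP^5$. Then this morphism is generically finite on $Y_3$. The multiples of $D$ have the same sections on $M_2$ and $M_3$, so $D$ is big on $Y_2$. Since $H$ is nef and big on $Y_2$, this gives $DH^4\cdot Y_2>0$, which contradicts Proposition \ref{P-num}. Therefore $Y_3=\PP^5$, and $Y$ is rational.

It remains to identify the linear system. The family over a line in $\PP^5$ has $R\equiv\pm(82,20,8)$ modulo $v$, so the nef class $H$ has degree $1$ on the line. The contractions of $M_2$ and $M_3$ defined by $H$ have the same target, and the second is finite and birational on $\PP^5$. Hence the normalization $Y_2^\nu$ has a birational morphism to $\PP^5$ which pulls $\cO(1)$ back to $H$.

The map $Y\dashrightarrow Y_2^\nu$ contracts no divisor, by Lemmas \ref{L-f} and \ref{L-W}. It extracts none, because the lines $L^\perp$ of Proposition \ref{P-lines} sweep out a set of dimension at most $3$. As $\mathrm{Cl}(Y)$ is torsion-free, we conclude that $H^0(Y,5\zeta+2h)=H^0(\PP^5,\cO(1))$. \hfill$\square$

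\subsection{Proof of Theorem \ref{T1}}
If $H^{2,2}(X,\ZZ)$ has rank $2$, then $X\times\PP^1$ is birational to $\PP(E)$, and we apply Theorem \ref{T2}. For the other members we use the theorem of Kontsevich and Tschinkel \cite{KT19}: if two smooth proper schemes over a discrete valuation ring of residue characteristic $0$ have birational generic fibres, then they have birational special fibres.

Any $X\in\cC_{62}$ is a fibre of a smooth family over a curve whose very general fibre is as in Theorem \ref{T2}. The geometric generic fibre is abstractly isomorphic to a very general fibre. So after a finite base change, the product of the generic fibre with $\PP^1$ is rational. Hence $X\times\PP^1$ is rational. \hfill$\square$

\section{Groups of odd order}
We prove Theorem \ref{T3}. In the space $\PP^{55}$ of cubics, the locus where the labelling stays algebraic has a smooth germ at $X$ \cite{Ha00}. Let $\widehat\cO$ be its complete local ring, $K$ the fraction field of $\widehat\cO$, and $T$ the tangent space. The group $G$ acts on $\widehat\cO$ and on the universal cubic $\mathcal X$ over it. It acts faithfully on $T$, since $T$ contains the tangent space $\mathfrak{pgl}_6$ to the orbit of $X$. It fixes $\ga$, since $\ga\mapsto-\ga$ does not preserve the labelling. Theorem \ref{T2} applies to the geometric generic fibre of $\mathcal X$.

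The sheaf $E$ is defined over $K$. Indeed, take an object of class $e$ on $X$ which is stable for a small generic deformation of $\Phi\sigma_*$. It is simple and $\Phi\sigma_*$-semistable. By \cite[\S\S30--31]{BLMNPS21}, it deforms along the locus where its class stays algebraic, and semistability is open in such a family. So its deformation over $K$ is $E$, up to shift.

The stability condition $\sigma_*$ does not depend on the line used to construct it \cite[Proposition 2.6]{LPZ23}, so the isomorphism class of $E$ is $G$-invariant. As $E$ is simple, $G$ acts semilinearly on $Y=\PP(E)$. Galois descent to $K^G$ gives forms $X'$ and $Y'$ of $\mathcal X_K$ and $Y$, a form $\PP_h$ of the ambient space, and a form $\PP_H$ of the target of $|H|$. The variety $Y'$ is birational to $\PP_H$. It is also birational to $X'\times\PP^1$, because its generic fibre over $X'$ is a conic which splits over an extension of odd degree.

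The Brauer classes of $\PP_H$ and $\PP_h$ are the obstructions to descending the line bundles $H$ and $h$, and they have odd order. The obstruction vanishes for the anticanonical classes $\ka$ of $Y$ and $3h$ of $\mathcal X_K$. Since $2(H-h)=5\ka-3h$, the two Brauer classes are equal, and $\PP_H\cong\PP_h$. Thus $X'\times\PP^1$ is birational to $\PP_h$ over $K^G$.

Finally, blow up the closed point of $\mathrm{Spec}\,\widehat\cO[[t]]$, where $G$ fixes $t$. The exceptional divisor gives a discrete valuation ring with residue field $\CC(T)$, on which $G$ acts faithfully. So $\mathcal X\times\PP^1$ and $\PP^5$ descend to smooth proper schemes over its ring of invariants, with birational generic fibres. By \cite{KT19}, their special fibres over $\CC(T)^G$ are birational. This gives the required $G$-birational map. \hfill$\square$

\begin{ex}
Let $X$ be the Fermat cubic $\sum_{i=1}^3(x_i^3+y_i^3)=0$, and let $G\cong\ZZ/3\ZZ$ permute the indices cyclically. Let $\omega$ be a primitive cube root of unity. The planes
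\[ \Pi_1:y_i=-x_i,\qquad\Pi_2:y_i=-\omega x_i,\qquad\Pi_3:y_i=-x_{i+1} \]
are $G$-invariant. The class $\Pi_1+\Pi_2+2\Pi_3$ has degree $4$ and square $26$, so it gives an invariant labelling of discriminant $3\cdot26-4^2=62$. The generator of $G$ is conjugate to $\mathrm{diag}(1,1,\omega,\omega,\omega^2,\omega^2)$. Hence Theorem \ref{T3} applies along a divisor in the corresponding $8$-dimensional symplectic family of \cite{LZ22,Ko24}.
\end{ex}

\appendix
\section{Chern numbers}
We prove Proposition \ref{P-num}. Note that $\ka/2=\zeta+h/2$ is the tautological class of the formal twist $E(h/2)$, whose Chern character is \eqref{E-ch} with $(p,q,m)=(2,6,1)$. By Lemma \ref{L-E}, $E$ has a two-term resolution by vector bundles and $Y$ has the expected dimension. Therefore
\begin{align*}
\sum_k\pi_*(\ka/2)^{k+1}&=\exp\Big(\sum_{k\geq1}(k-1)!\,\ch_k(E(h/2))\Big)\\
&=1+3h+\big(\tfrac{49}{12}h^2+\ga\big)+\tfrac32h^3+\tfrac5{16}h^4 .
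\end{align*}
On $Y$ this gives
\begin{equation}\label{E-Y}
\begin{array}{c|c|c|c|c|c|c}
\ka^5&\ka^4h&\ka^3h^2&\ka^2h^3&\ka h^4&\ka^3\ga&\ka\ga^2\\ \hline
30&72&98&36&6&496/3&124/3
\end{array}
\end{equation}
and hence
\[ \int_YH^5=-550,\qquad\int_Y\ka H^4=-204 . \]

We twist the universal family on $M_1$ formally by a rational combination of $\ka$ and $h$, so that it pulls back to $\cV$. The formulas \eqref{E-Port} remain valid. By \eqref{E-P} and $(e,e')=-6$, we have $f^*U=E'^\vee(\zeta)-\cO^6$. The class $E'(h/2)^\vee$ has rank $8$, and by \eqref{E-ch} its total Chern class is
\[ \sum_j b_j=1-2h+\big(\tfrac{11}3h^2-\ga\big)-\tfrac72h^3+\tfrac{35}8h^4 . \]
So the Chern classes of $f^*U$ are $c_k=\sum_j\binom{8-j}{k-j}b_j(\ka/2)^{k-j}$. Explicitly,
\begin{align*}
c_1&=4\ka-2h,\\
c_2&=7\ka^2-7\ka h+\tfrac{11}3h^2-\ga,\\
c_3&=7\ka^3-\tfrac{21}2\ka^2h+\ka(11h^2-3\ga)-\tfrac72h^3,\\
c_4&=\tfrac{35}8\ka^4-\tfrac{35}4\ka^3h+\tfrac54\ka^2(11h^2-3\ga)-\tfrac{35}4\ka h^3+\tfrac{35}8h^4,\\
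c_5&=\tfrac74\ka^5-\tfrac{35}8\ka^4h+\tfrac56\ka^3(11h^2-3\ga)-\tfrac{35}4\ka^2h^3+\tfrac{35}4\ka h^4 .
\end{align*}
From \eqref{E-Port} and \eqref{E-Y} we obtain the following values.
\[
\begin{array}{c|ccccccc}
\beta&\ka^2&\ka h&h^2&\ka\eta&h\eta&\eta^2&c_2(U)\\ \hline
f^*i_*\beta&\ka^2c_3&\ka hc_3&h^2c_3&\ka c_4&hc_4&c_5&c_2c_3\\
\int_Yf^*i_*\beta&-90&-150&374&-60&-100&-40&758\\
\la\beta\ra&45&75&-187&30&50&20&-379
\end{array}
\]
Since $c_1(N)=c_1(U)+2\eta$ and $c_2(N)=c_2(U)+c_1(U)\eta+\eta^2$, we get
\begin{gather*}
\la H^2\ra=47,\qquad\la Hc_1(N)\ra=-162,\qquad\la c_1(N)^2\ra=-1068,\qquad\la c_2(N)\ra=-339,\\
\la\ka(4H-c_1(N))\ra=\la6\ka^2-2\ka\eta\ra=210 .
\end{gather*}
The morphism $\widetilde Y\to Y_2$ is birational, so Lemma \ref{L-flop} gives
\[ H^5\cdot Y_2=-550+(470+810-1068+339)=1,\qquad\ka H^4\cdot Y_2=-204+210=6 . \]
As $D=6H-\ka$, Proposition \ref{P-num} follows. \hfill$\square$

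\begin{rem}
Riemann--Roch on $X$ gives $\chi(Y,5\zeta+2h)=6$ directly from \eqref{E-ch}. This is not used in the proof, and it agrees with Theorem \ref{T2}.
\end{rem}

\begin{thebibliography}{BLMNPS21}
\bibitem[AL17]{AL17} N. Addington and M. Lehn, \emph{On the symplectic eightfold associated to a Pfaffian cubic fourfold}, J. Reine Angew. Math. 731 (2017).
\bibitem[BB17]{BB17} A. Bayer and T. Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).
\bibitem[BLMNPS21]{BLMNPS21} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
\bibitem[BLMS23]{BLMS23} A. Bayer, M. Lahoz, E. Macr\`i and P. Stellari, \emph{Stability conditions on Kuznetsov components}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
\bibitem[BM14a]{BM14a} A. Bayer and E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
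\bibitem[BM14b]{BM14b} A. Bayer and E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. 198 (2014).
\bibitem[BGM25]{BGM25} S. Billi, A. Grossi and L. Marquand, \emph{Cubic fourfolds with a symplectic automorphism of prime order}, arXiv:2501.03869.
\bibitem[FMOS22]{FMOS22} L. Flapan, E. Macr\`i, K. O'Grady and G. Sacc\`a, \emph{The geometry of antisymplectic involutions, I}, Math. Z. 300 (2022).
\bibitem[Fu98]{Fu98} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Ha00]{Ha00} B. Hassett, \emph{Special cubic fourfolds}, Compositio Math. 120 (2000).
\bibitem[KKPY25]{KKPY25} L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem[Ko24]{Ko24} K. Koike, \emph{Cubic fourfolds with symplectic automorphisms}, arXiv preprint (2024).
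\bibitem[KT19]{KT19} M. Kontsevich and Yu. Tschinkel, \emph{Specialization of birational types}, Invent. Math. 217 (2019).
\bibitem[Ku04]{Ku04} A. Kuznetsov, \emph{Derived categories of cubic and $V_{14}$ threefolds}, Proc. Steklov Inst. Math. 246 (2004).
\bibitem[KM09]{KM09} A. Kuznetsov and D. Markushevich, \emph{Symplectic structures on moduli spaces of sheaves via the Atiyah class}, J. Geom. Phys. 59 (2009).
\bibitem[LZ22]{LZ22} R. Laza and Z. Zheng, \emph{Automorphisms and periods of cubic fourfolds}, Math. Z. 300 (2022).
\bibitem[LLSvS17]{LLSvS17} C. Lehn, M. Lehn, C. Sorger and D. van Straten, \emph{Twisted cubics on cubic fourfolds}, J. Reine Angew. Math. 731 (2017).
\bibitem[LPZ23]{LPZ23} C. Li, L. Pertusi and X. Zhao, \emph{Twisted cubics on cubic fourfolds and stability conditions}, Algebr. Geom. 10 (2023); arXiv:1802.01134.
\bibitem[Ma01]{Ma01} E. Markman, \emph{Brill--Noether duality for moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 10 (2001).
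\bibitem[OA26]{OA26} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint (2026), github.com/openai/math.
\bibitem[Ou21]{Ou21} G. Ouchi, \emph{Automorphism groups of cubic fourfolds and K3 categories}, Algebr. Geom. 8 (2021).
\bibitem[RS19]{RS19} F. Russo and G. Staglian\`o, \emph{Congruences of 5-secant conics and the rationality of some admissible cubic fourfolds}, Duke Math. J. 168 (2019).
\bibitem[RS23]{RS23} F. Russo and G. Staglian\`o, \emph{Trisecant flops, their associated K3 surfaces and the rationality of some cubic fourfolds}, J. Eur. Math. Soc. 25 (2023).
\bibitem[TZ26]{TZ26} Yu. Tschinkel and Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.
\bibitem[Un26]{Un26} \emph{Odd-degree unirationality of special cubic fourfolds}, preprint, arXiv:2612.21182.
\bibitem[Vo17]{Vo17} C. Voisin, \emph{On the universal $\mathrm{CH}_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. 19 (2017).
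\end{thebibliography}
\end{document}
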